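\documentclass[11pt,reqno]{amsart}
\allowdisplaybreaks[4]
\usepackage{amssymb}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Exa}{Example}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\top}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The whole eigenvector matrix]{The distribution of the whole eigenvector matrix of a Wigner matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 28C10, 60E15}
\keywords{Wigner matrices, eigenvectors, Haar distribution, Wasserstein distance}

\begin{abstract}
Let $M_n$ be an $n\times n$ real Wigner matrix whose entries have finite variance, let $U_n$ be its matrix of eigenvectors, and let $\Gamma_n$ be the diagonal matrix of semicircle quantiles. We work with the Wasserstein distance of the normalized Hilbert--Schmidt norm. We prove that a random orthogonal matrix $V_n$ has asymptotically the law of $U_n$ as soon as $V_n\Gamma_nV_n^\tp$ has asymptotically the law of $M_n$. Thus the law of the whole matrix $U_n$ is asymptotically invariant under rotations within blocks of $o(n)$ consecutive eigenvectors. We deduce that any $o(n)$ rows of $U_n$ are jointly asymptotically Haar distributed, and that this fails for a positive proportion of the rows unless the entries are Gaussian. No moment matching and no smoothness is assumed, so Bernoulli matrices are included.
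\end{abstract}

\maketitle

\section{Introduction}
Throughout, $M_n=n^{-1/2}(v_{ij})$ is a real symmetric $n\times n$ matrix of the following kind.

\begin{defi}[Wigner matrix]
The matrix $M_n$ is a Wigner matrix with entry law $\mu$ if the variables $v_{ij}$, $i\le j$, are independent, those above the diagonal have the law $\mu$, with mean $0$ and variance $1$, and those on the diagonal share a centered law of finite variance. Neither law depends on $n$.
\end{defi}

\begin{Exa}
The GOE has $\mu=N(0,1)$ and $N(0,2)$ variables on the diagonal. A Bernoulli matrix has uniform $\pm1$ variables $v_{ij}$.
\end{Exa}

Write
\[
M_n=U_n\Lambda_nU_n^\tp,\qquad \Lambda_n=\mathrm{diag}(\lambda_1\le\dots\le\lambda_n),\qquad U_n=(\mathbf u_1,\dots,\mathbf u_n).
\]
To make $U_n$ well defined, we draw an independent uniformly random orthonormal basis in each eigenspace. For a simple eigenvalue this amounts to a random sign.

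The eigenvector matrix of the GOE is Haar distributed. How much of this survives for other entry laws? For sample covariance matrices, Silverstein \cite{Sil} proposed to fix a unit vector $\mathbf x$ and to ask whether
\[
\mathbf y=(y_1,\dots,y_n)^\tp=U_n^\tp\mathbf x
\]
resembles a uniform point of the sphere. Bao, Pan and Zhou \cite{BPZ}, building on \cite{BP}, verified one consequence of uniformity for Wigner matrices. They showed that $\sqrt{n/2}\sum_{a\le nt}(y_a^2-1/n)$ converges to the Brownian bridge if $\|\mathbf x\|_\infty\to0$, the tails are subexponential and four moments are Gaussian. Benaych-Georges \cite{BG} studied a two-parameter process, whose limit depends on the fourth moment of $\mu$.

Much has been learned since. Normality of finitely many eigenvector entries was proved under moment matching in \cite{KY,TV} and without it in \cite{BY,MY}, and quantitative versions are given in \cite{BL}. Quadratic forms in eigenvectors are treated in \cite{CES}, extreme entries in \cite{Osm}, and order statistics of edge eigenvectors in \cite{BBS}. These results concern a limited number of entries or particular statistics, and they assume many moments. Delocalization in the bulk is known under $2+\varepsilon$ moments \cite{Agg}.

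Here we study the law of the entire vector $\mathbf y$, and of the entire matrix $U_n$. If $\mu$ has finite support, these laws are singular with respect to the Haar measure, so we compare laws by coupling. Let $|A|$ denote the Hilbert--Schmidt norm of a matrix, and put $\|A\|=n^{-1/2}|A|$, so that orthogonal matrices have norm one. For random matrices $A$ and $B$ let
\[
\dd(A,B)=\inf\big(\E\|A-B\|^2\big)^{1/2},
\]
where the infimum is over all couplings. Let $\Gamma=\mathrm{diag}(\gamma_1,\dots,\gamma_n)$, where $\gamma_a$ is the $(a/n)$-quantile of the semicircle law.

\begin{defi}[Approximate eigenbasis]
A sequence $V_n$ of random orthogonal matrices is an approximate eigenbasis of $M_n$ if $\dd(V_n\Gamma V_n^\tp,M_n)\to0$.
\end{defi}

By the semicircle law, $U_n$ is an approximate eigenbasis. The requirement is weak: it ignores the signs of the columns, and it allows an arbitrary mixing of $o(n)$ neighbouring columns. Our main theorem says that it nevertheless determines the law.

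\begin{thm}\label{th.1}
Let $M_n$ be a Wigner matrix. A sequence $V_n$ of random orthogonal matrices satisfies $\dd(V_n,U_n)\to0$ if and only if it is an approximate eigenbasis of $M_n$.
\end{thm}

Below, $\mathcal W_2$ is the quadratic Wasserstein distance on $\mathbb R$.

\begin{cor}\label{cor.1}
Let $M_n$ be a Wigner matrix with entry law $\mu$.

(1) (Invariance.) If $O_n$ is a random orthogonal matrix, possibly dependent on $M_n$, with $\E\|O_n\Gamma-\Gamma O_n\|^2\to0$, then $\dd(U_nO_n,U_n)\to0$. This applies to independent Haar rotations of blocks of $o(n)$ consecutive eigenvectors.

(2) (Stability.) If $M_n'$ is any random symmetric matrix with $\dd(M_n',M_n)\to0$, then its eigenvector matrix satisfies $\dd(U_n',U_n)\to0$. On the other hand, if $M'_n$ is a Wigner matrix with entry law $\mu'$, then $\liminf\dd(U_n',U_n)\ge\frac14\mathcal W_2(\mu,\mu')$. In particular, the whole matrix $U_n$ is asymptotically Haar distributed if and only if $\mu$ is Gaussian.

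(3) (Independence.) Let $\Xi_n$ be a discrete function of $M_n$ with Shannon entropy $o(n^2)$. Then there is a copy $U_n'$ of $U_n$, independent of $\Xi_n$, with $\E\|U_n-U_n'\|^2\to0$.
\end{cor}

Part (2) should be contrasted with noise sensitivity \cite{BLZ,ZK}. Resampling a vanishing fraction of the entries can make the new eigenvectors almost orthogonal to the old ones. So the coupling of $U_n$ and $U_n'$ is not the one suggested by a given coupling of $M_n$ and $M_n'$.

Our second theorem determines how many rows of $U_n$ are Haar distributed. Let $\one=(1,\dots,1)^\tp$. A $k$-frame is an $n\times k$ matrix with orthonormal columns.

\begin{thm}\label{th.2}
Let $M_n$ be a Wigner matrix with entry law $\mu$, and let $X_n$ be a deterministic $k$-frame, where $1\le k=k_n=o(n)$. Suppose that $\mu$ is symmetric or that $|X_n^\tp\one|^2=o(nk)$. Then $M_n$ and $U_n$ can be coupled with a Haar distributed $k$-frame $Q_n$ so that
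\begin{equation}\label{rows}
\E|U_n^\tp X_n-Q_n|^2=o(k).
\end{equation}
The frame $Q_n$ can be taken independent of the vector of all eigenvalues rounded down to multiples of $e^{-\sqrt n}$.

Conversely, if $X_n$ consists of $k\ge cn$ coordinate vectors for some $c>0$, then \eqref{rows} is possible only if $\mu$ is Gaussian.
\end{thm}

The condition $|X_n^\tp\one|^2=o(nk)$ holds whenever $k\to\infty$, and whenever the columns of $X_n$ are coordinate vectors.

\begin{rem}
For $k=1$, the theorem places $\mathbf y$ within Euclidean distance $o(1)$ of a uniform point of the sphere. Hence $\E|f(\mathbf y)-\int f|\to0$ uniformly over all $1$-Lipschitz functions $f$ on the sphere, and the empirical law of the numbers $\sqrt n\,y_a$ converges to $N(0,1)$ in $\mathcal W_2$, in probability. For fixed $k$, the overlaps of a uniformly chosen eigenvector with $k$ given orthonormal vectors are asymptotically independent and normal. To our knowledge, even this last consequence was not known under a finite variance alone.
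\end{rem}

\begin{rem}
The distance $\dd$ does not see a single prescribed eigenvector. Nor does \eqref{rows} see the fluctuations of order $n^{-1/2}$ studied in \cite{BPZ,BG}, which depend on higher moments. We do not treat complex entries, or the vector $\mathbf x=\one/\sqrt n$ for asymmetric $\mu$.
\end{rem}

The proof uses only macroscopic information about the spectrum, and it has three steps. First we record the spectral projections of $M_n$ at a small fixed energy resolution $1/T$. A Gaussian component of variance $K/T$, with $K$ large, moves these projections by a large amount. We show that it hardly changes their joint law when $T\to\infty$. Second, such a component makes the eigenvectors Haar distributed within energy windows much shorter than $K/T$. Third, rotations within still shorter windows, of length comparable to $1/T$, carry too little entropy to spoil this.

The first step is the main one. Comparison along the Ornstein--Uhlenbeck flow is due to Bourgade and Yau \cite{BY}. The usual entrywise Taylor expansion is not available here, since our test functions are only Lipschitz and depend on about $n^2$ variables. We use instead that the spectral projections respond mainly to a subspace of perturbations of dimension $O(n^2/T)$. The matrix entries have almost orthogonal projections on this subspace, so their errors cancel after a small Gaussian smoothing. Absorbing jumps into a Gaussian smoothing is close to the method of Bonis \cite{Bon}. That entropy can force the distribution of approximate eigenvectors was discovered by Backhausz and Szegedy \cite{BS}, for random regular graphs and by a different argument.

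Section 2 collects the tools. Section 3 reduces Theorem \ref{th.1} to a comparison lemma and proves Corollary \ref{cor.1}. The comparison lemma is proved in Section 4, and Theorem \ref{th.2} in Section 5.

The letter $C$ denotes absolute constants, and $\|\cdot\|_{op}$ is the operator norm. We write $\dd_1(A,B)=\inf\E\|A-B\|$. By Kantorovich duality, $\dd_1(A,B)$ is the supremum of $\E f(A)-\E f(B)$ over functions $f$ that are $1$-Lipschitz for $\|\cdot\|$. For orthogonal matrices, $\dd_1\le\dd\le\sqrt{2\dd_1}$.

\section{Preliminaries}
Let $\rho$ be the semicircle law. Its density $\rho(x)=\frac1{2\pi}\sqrt{4-x^2}$ on $[-2,2]$ is at most $1/\pi$. The semicircle law, truncation and the Hoffman--Wielandt inequality give, for every Wigner matrix,
\begin{equation}\label{sc}
\E\|M_n-U_n\Gamma U_n^\tp\|^2=\E\|\Lambda_n-\Gamma\|^2\to0 .
\end{equation}
Call a Wigner matrix \emph{regular} if its entries are sub-Gaussian. We need the following known facts.

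\begin{lem}[\cite{AGZ,EYY}]\label{lem.known}
Let $A$ and $A'$ be independent regular Wigner matrices.

(1) The extreme eigenvalues of $A$ converge to $\pm2$ in probability, and each moment of $\|A\|_{op}$ is bounded in $n$.

(2) If $f$ is bounded and continuous, or the indicator of an interval, then in probability
\[
\max_{i,j}\Big|f(A)_{ij}-\delta_{ij}\int f\,d\rho\Big|\to0 .
\]

(3) Normalized traces of polynomials in $(A,A')$ converge in probability to those of a free pair of standard semicircular elements.
\end{lem}

Part (2) follows from the entrywise semicircle law \cite[Theorem 2.1]{EYY} at fixed spectral parameters. Indeed, that law shows that the spectral measures of the vectors $\mathbf e_i$ and $(\mathbf e_i\pm\mathbf e_j)/\sqrt2$ converge to $\rho$ uniformly in $i\ne j$.

\begin{lem}\label{lem.joint}
Let $A$ be a regular Wigner matrix, $W$ an independent GOE matrix, and $B=qA+\sqrt{1-q^2}\,W$ with $q\in(0,1)$. The measure
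\[
\pi_n=\frac1n\sum_{a,b}\langle\mathbf u_a(A),\mathbf u_b(B)\rangle^2\,\delta_{(\lambda_a(A),\lambda_b(B))}
\]
converges weakly in probability to a measure $\pi$ with both marginals equal to $\rho$. For $\sigma,r>0$,
\begin{equation}\label{joint}
\int|e^{\ii\sigma x}-e^{\ii\sigma y}|^2d\pi\le C(1-q)\sigma,\qquad \pi(|x-y|>r)\le \frac{C(1-q)}{r}.
\end{equation}
\end{lem}

\begin{proof}
The moments of $\pi_n$ are the numbers $n^{-1}\tr A^jB^k$. They converge to those of two semicircular elements with correlation $q$. Let $p_j$ be the orthonormal polynomials of $\rho$. In the Fock space model \cite{NS}, $p_j$ of the semicircular element of a unit vector maps the vacuum to the $j$-th tensor power of that vector. Hence $\int p_j(x)p_k(y)\,d\pi=\delta_{jk}q^j$. Also,
\[
\frac{p_j(x)-p_j(y)}{x-y}=\sum_{i<j}p_i(x)p_{j-1-i}(y).
\]
For smooth $f=\sum c_jp_j$ we get
\[
\int|f(x)-f(y)|^2d\pi=2\sum_j(1-q^j)|c_j|^2\le2(1-q)\iint\Big|\frac{f(x)-f(y)}{x-y}\Big|^2\rho(dx)\rho(dy).
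\]
For $f=e^{\ii\sigma x}$ the last integrand is at most $\min(\sigma^2,4/(x-y)^2)$, which gives the first bound. The second follows by averaging over $\sigma\in[0,2/r]$, since the average of $|e^{\ii\sigma u}-1|^2$ is at least $1$ when $|u|\ge r$.
\end{proof}

For $p\ge1$, split $\{1,\dots,n\}$ into the blocks $I_j=\{a:(j-1)n/p<a\le jn/p\}$. Let $\mathcal O_p$ be the group of orthogonal matrices that are block diagonal for this partition. Note that $\mathcal O_{p\ell}\subset\mathcal O_p$. Let $\mathcal O_p^+$ be the identity component of $\mathcal O_p$.

In the Hilbert--Schmidt metric, $SO(m)$ has Ricci curvature $(m-2)/4$; see \cite[Section 4.4]{AGZ}. So the curvature of $\mathcal O_p^+$ is at least $n/(8p)$ for large $n$. The Bakry--\'Emery logarithmic Sobolev inequality and the Otto--Villani theorem \cite{OV} then give the following.

\begin{lem}[\cite{AGZ,OV}]\label{lem.group}
Fix $p$, let $n$ be large, and let $O$ be Haar distributed on $\mathcal O_p^+$.

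(1) If $g$ is $1$-Lipschitz for $\|\cdot\|$, then $\log\E e^{s(g(O)-\E g(O))}\le4ps^2/n^2$ for all real $s$.

(2) If $O'$ has a smooth density $e^{\mathcal V}$ with respect to the law of $O$, then
\[
\dd(O',O)^2\le\frac{64p^2}{n^3}\,\E|\nabla\mathcal V(O')|^2 .
\]
\end{lem}

Finally, we encode spectral projections at resolution $1/T$. For an integer $T\ge1$ and a real symmetric matrix $B$, put
\[
F(B)=T^{-1/2}\big(e^{\ii B},e^{2\ii B},\dots,e^{T\ii B}\big).
\]
We regard $(\mathbb C^{n\times n})^T$ as a real Euclidean space, with norms $|\cdot|$ and $\|\cdot\|=n^{-1/2}|\cdot|$. Duhamel's formula bounds the derivatives of $F$ in symmetric directions:
\begin{equation}\label{duh}
\big|D^jF(B)[E_1,\dots,E_j]\big|\le T^j|E_1|\cdots|E_j| .
\end{equation}
In particular $F$ is $T$-Lipschitz. If $B$ has eigenpairs $(\lambda_a,\mathbf u_a)$, the divided difference formula gives
\begin{equation}\label{DF}
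|DF(B)[E]|^2=\sum_{a,b}\kappa(\lambda_a-\lambda_b)\langle\mathbf u_a,E\mathbf u_b\rangle^2,
\end{equation}
where
\[
\kappa(x)=\frac{\omega(x)}{x^2},\qquad\omega(x)=\frac1T\sum_{\sigma=1}^T|e^{\ii\sigma x}-1|^2 .
\]
The same formula extends $DF(B)$ to all real matrices $E$. We have
\begin{equation}\label{kappa}
\kappa(x)\le\min(T^2,4/x^2),\qquad\int_{\mathbb R}\kappa\le8T,\qquad \omega(x)\ge1\ \text{ for }10/T\le|x|\le4 .
\end{equation}
The last bound holds because $|\sum_{\sigma=1}^Te^{\ii\sigma x}|\le1/|\sin(x/2)|\le5/|x|$ for $|x|\le4$.

\section{Uniqueness of the approximate eigenbasis}
For each $T$, truncate, center and rescale the off-diagonal variables $v_{ij}$. This gives bounded variables $v_{ij}^{(T)}$ with mean $0$, variance $1$ and $\E(v_{ij}-v_{ij}^{(T)})^2\le T^{-4}$. They converge in $L^2$ as $T\to\infty$, so
\begin{equation}\label{UI}
\epsilon(R):=\sup_T\E\big[(1+(v_{12}^{(T)})^2)\,1_{\{|v_{12}^{(T)}|>R\}}\big]\to0\qquad(R\to\infty).
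\end{equation}
Let $H$ be the Wigner matrix with these variables off the diagonal and independent $N(0,2)$ variables on it. Then
\begin{equation}\label{trunc}
\limsup_n\dd(M_n,H)\le T^{-2}.
\end{equation}
Let $W$ be an independent GOE matrix, and put
\[
H_t=\sqrt{1-t}\,H+\sqrt t\,W .
\]
This is a regular Wigner matrix. Let $U^t$ be its eigenvector matrix. Theorem \ref{th.1} rests on the next two lemmas.

\begin{lem}\label{lem.comp}
For every fixed $K\ge1$,
\[
\lim_{T\to\infty}\limsup_{n\to\infty}\dd_1\big(F(H),F(H_{K/T})\big)=0 .
\]
\end{lem}

\begin{lem}\label{lem.mix}
Fix $T$, $p$ and $t\in(0,1)$. If $O$ is Haar distributed on $\mathcal O_p$ and independent of $U^t$, then
\[
\limsup_{n\to\infty}\dd(U^t,U^tO)^2\le\frac{C}{pt}.
\]
\end{lem}

Lemma \ref{lem.comp} is proved in Section 4.

\begin{proof}[Proof of Lemma \ref{lem.mix}]
Let $\Lambda$ be the eigenvalue matrix of $H_t$. Given $H$, the density of $H_t$ at $B$ is proportional to $\exp(-\frac n{4t}|B-\sqrt{1-t}\,H|^2)$. By the Weyl integration formula, given $H$ and $\Lambda$, the matrix $U^t$ has a density proportional to $e^{\mathcal V}$ with respect to the Haar measure, where
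\[
\mathcal V(U)=\frac{n\sqrt{1-t}}{2t}\tr(U\Lambda U^\tp H).
\]
Condition also on the coset $U^t\mathcal O_p$. Then $U^tO$ is uniform on this coset. The function $\mathcal V$ is invariant under changes of sign of the columns, so $U^t$ gives equal mass to the components of the coset. We may therefore apply Lemma \ref{lem.group}(2) on each component.

Let $U_j$ and $\Lambda_j$ be the parts of $U^t$ and $\Lambda$ indexed by $I_j$. Let $P_j=U_jU_j^\tp$, and let $\Delta_j$ be the diameter of the spectrum of $\Lambda_j$. For antisymmetric $\Omega$, the derivative of $\tr(U\Lambda U^\tp H)$ along $Ue^{s\Omega}$ is $\tr(\Omega[\Lambda,U^\tp HU])$. Write
\[
H=\sqrt{1-t}\,H_t+\sqrt t\,Z,\qquad Z=\sqrt t\,H-\sqrt{1-t}\,W .
\]
The term containing $H_t$ drops out of the commutator. So the gradient along the coset satisfies
\[
|\nabla\mathcal V|^2\le\frac{n^2}{4t}\sum_j\big|[\Lambda_j,U_j^\tp ZU_j]\big|^2\le\frac{n^3}{4t}\sum_j\Delta_j^2\|P_jZP_j\|^2 .
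\]

The pair $(H_t,Z)$ is an orthogonal transform of $(H,W)$, so it converges to a free semicircular pair. Approximating indicators by polynomials and using Lemma \ref{lem.known}(1), we obtain $\|P_jZP_j\|^2\to p^{-2}$. Moreover, $\Delta_j$ converges to the length $\bar\Delta_j$ of the $j$-th interval of $\rho$-mass $1/p$. Both limits hold in probability, with bounded moments. Hence
\[
\limsup_n\dd(U^t,U^tO)^2\le\frac{16}t\sum_j\bar\Delta_j^2\le\frac{16}{pt}\int_{-2}^2\frac{dx}{\rho(x)},
\]
where the last step is the Cauchy--Schwarz inequality on each interval. The integral is finite.
\end{proof}

The next lemma shows that $F$ determines the eigenvectors up to rotations within blocks. The one after it shows that such rotations are harmless.

\begin{lem}\label{lem.flag}
For orthogonal matrices $V,V'$ and an integer $r\ge1$,
\[
\min_{S\in\mathcal O_r}\|VS-V'\|^2\le2\|F(V\Gamma V^\tp)-F(V'\Gamma V'^\tp)\|^2+Cr\Big(\frac1T+\frac1n\Big).
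\]
\end{lem}

\begin{proof}
Put $Y=V^\tp V'$, and let $Y_j$ be its $r$ diagonal blocks. Choose the blocks of $S$ to be the orthogonal polar factors of the $Y_j$. The singular values of $Y_j$ are at most one, so $\tr S^\tp Y\ge\sum_j|Y_j|^2$. Thus $|VS-V'|^2$ is at most twice the sum of $Y_{ab}^2$ over pairs $a,b$ in different blocks. On the other hand,
\[
|F(V\Gamma V^\tp)-F(V'\Gamma V'^\tp)|^2=\sum_{a,b}\omega(\gamma_a-\gamma_b)Y_{ab}^2 .
\]
By \eqref{kappa}, this bounds the contribution of the pairs with $|\gamma_a-\gamma_b|\ge10/T$. The remaining pairs in different blocks involve at most $Cr(n/T+1)$ rows of $Y$, and each row has norm one.
\end{proof}

\begin{lem}\label{lem.net}
Fix $p\ge1$ and $\ell\ge2$. For a function $f$ on the orthogonal group that is $1$-Lipschitz for $\|\cdot\|$, put $f^*(V)=\max_{S\in\mathcal O_{p\ell}}f(VS)$. If $O$ is Haar distributed on $\mathcal O_p$, then uniformly in $f$ and in the orthogonal matrix $V$,
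\[
\E f^*(VO)\le\E f(VO)+C\sqrt{\frac{\log\ell}{\ell}}+o(1).
\]
\end{lem}

\begin{proof}
Changing the signs of at most $p$ columns turns $O$ into a Haar element $O^+$ of $\mathcal O_p^+$, and $\|O-O^+\|\le2\sqrt{p/n}$. For each $S\in\mathcal O_{p\ell}$ we therefore have
\[
\E f(VO^+S)=\E f(VOS)+o(1)=\E f(VO)+o(1).
\]
By a volume bound in each block, $\mathcal O_{p\ell}$ has a $(1/\ell)$-net $\mathcal N$ in the operator norm with $\log\#\mathcal N\le2n^2\log(3\ell)/(p\ell)$. By Lemma \ref{lem.group}(1), the expected maximum over $S\in\mathcal N$ of the centered variables $f(VO^+S)-\E f(VO^+S)$ is at most $4n^{-1}\sqrt{p\log\#\mathcal N}$. Passing from $\mathcal N$ to the whole group costs at most $1/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.1}]
The ``only if'' part follows from \eqref{sc} and
\begin{equation}\label{four}
\|V\Gamma V^\tp-U\Gamma U^\tp\|\le4\|V-U\| .
\end{equation}

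Now let $V=V_n$ be an approximate eigenbasis. Fix integers $\ell\ge2$ and $p>2\ell$, and set
\[
T=p\ell^2,\qquad t=\frac\ell p=\frac{\ell^3}T .
\]
Since $F$ is $T$-Lipschitz, \eqref{trunc} and \eqref{sc} for $H_t$ give
\[
\limsup_n\dd_1\big(F(V\Gamma V^\tp),F(U^t\Gamma (U^t)^\tp)\big)\le\delta:=\frac1T+\limsup_n\dd_1(F(H),F(H_t)).
\]
For fixed $\ell$, Lemma \ref{lem.comp} with $K=\ell^3$ shows that $\delta\to0$ as $p\to\infty$.

Let $f$ be $1$-Lipschitz, and let $f^*$ and $O$ be as in Lemma \ref{lem.net}, with $O$ independent of $U^t$. The function $f^*$ is $1$-Lipschitz and right invariant under $\mathcal O_{p\ell}$. We apply in turn Lemma \ref{lem.flag} with $r=p\ell$, Lemma \ref{lem.mix} and Lemma \ref{lem.net}. Up to errors that vanish as $n\to\infty$, uniformly in $f$,
\begin{align*}
\E f(V)\le\E f^*(V)&\le\E f^*(U^t)+C\delta+C\ell^{-1/2}\\
&\le\E f^*(U^tO)+C\delta+C\ell^{-1/2}\\
&\le\E f(U^tO)+C\delta+C\sqrt{\log\ell/\ell}.
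\end{align*}
By duality this bounds $\limsup_n\dd_1(V,U^tO)$. Choose first $\ell$ and then $p$ large. We have shown that for every $\varepsilon>0$ there are an integer $p$ and a regular Wigner matrix $B=H_t$, with eigenvector matrix $U_B$, such that
\begin{equation}\label{model}
\limsup_n\dd(V_n,U_BO)\le\varepsilon\quad\text{for every approximate eigenbasis }V_n.
\end{equation}
This applies to $U_n$ as well, and the triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.1}]
For (1), note that $\|U_nO_n\Gamma O_n^\tp U_n^\tp-U_n\Gamma U_n^\tp\|=\|O_n\Gamma-\Gamma O_n\|$. So $U_nO_n$ is an approximate eigenbasis.

In the first statement of (2), the Hoffman--Wielandt inequality and \eqref{sc} show that $U_n'$ is an approximate eigenbasis of $M_n$. The second statement follows from \eqref{sc}, \eqref{four} and the entrywise bound $\dd(M_n,M_n')^2\ge\frac{n-1}n\mathcal W_2(\mu,\mu')^2$. The third follows by taking $M_n'$ to be the GOE. If $\mu$ is Gaussian, the two matrices differ only on the diagonal, which is negligible for $\dd$.

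For (3) we use Marton's inequality \cite{Mar}. It states that a law with relative entropy $D$ with respect to a product measure on $m$ coordinates can be coupled with that measure so that the expected number of disagreements is at most $\sqrt{mD/2}$. The relative entropy of the law of $M_n$ given $\Xi_n$ has mean $o(n^2)$. Hence there is a copy $M_n'$ of $M_n$, independent of $\Xi_n$, that differs from $M_n$ in $o(n^2)$ entries on average. Square integrability of the entries gives $\E\|M_n-M_n'\|^2\to0$. So, for $\xi$ outside a set of vanishing probability, the law of $U_n\Gamma U_n^\tp$ given $\Xi_n=\xi$ is within $o(1)$ of the law of $M_n$. Apply Theorem \ref{th.1} along the worst sequence of such $\xi$. It shows that the conditional laws of $U_n$ are uniformly within $o(1)$ of its unconditional law. Coupling them for each $\xi$ gives $U_n'$.
\end{proof}

\section{Comparison with the Gaussian divisible matrix}
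In this section we prove Lemma \ref{lem.comp}. Fix $L\ge1$. By Lasry--Lions regularization \cite{LL} and mollification, every function on $(\mathbb C^{n\times n})^T$ that is $1$-Lipschitz for $\|\cdot\|$ is uniformly within $C/L$ of a smooth function $\Phi$ with
\begin{equation}\label{Phi}
|\nabla\Phi|\le n^{-1/2},\qquad\|\nabla^2\Phi\|_{op}\le L/n .
\end{equation}
The constant does not depend on the dimension. Here and below, derivatives refer to the unnormalized norm $|\cdot|$. Put $\phi=\Phi\circ F$. Fix also $\theta\in(0,1)$, and let $\tau=\theta/T$.

\begin{lem}\label{lem.der}
Let $R\ge1$, $1\le N\le T$ and $\tau\le t\le1/2$. Then
\[
\limsup_{n\to\infty}\ \sup_\Phi\Big|\frac d{dt}\E\phi(H_t)\Big|\le CLT\big(\epsilon(R)+R^3N^{-1/4}\big)+C_*\sqrt T,
\]
where the supremum is over smooth $\Phi$ satisfying \eqref{Phi}, and $C_*$ depends only on $L,R,N$ and $\theta$. For fixed $L$ and $T$, the derivative is bounded uniformly in $n$, $t$ and $\Phi$.
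\end{lem}

\begin{proof}[Proof of Lemma \ref{lem.comp}, given Lemma \ref{lem.der}]
By Lemma \ref{lem.joint},
\[
\limsup_n\E\|F(H)-F(H_\tau)\|^2\le C\tau T=C\theta .
\]
Integrate Lemma \ref{lem.der} over $[\tau,K/T]$, using the reverse Fatou lemma. For large $T$ we get
\[
\limsup_n\dd_1\big(F(H),F(H_{K/T})\big)\le C\sqrt\theta+\frac CL+CKL\big(\epsilon(R)+R^3N^{-1/4}\big)+\frac{C_*K}{\sqrt T}.
\]
Let $T\to\infty$, then $N\to\infty$, then $R\to\infty$, and finally $L\to\infty$ and $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.der}]
Write $B=H_t$. Let $e=\{i,j\}$ range over pairs with $i<j$, and put
\[
E_e=\mathbf e_i\mathbf e_j^\tp+\mathbf e_j\mathbf e_i^\tp,\qquad x_e=\sqrt{1-t}\,v_{ij}^{(T)},\qquad a_e=DF(B)[E_e].
\]
Constants in $O(\cdot)$ may depend on $L$, $R$, $T$ and the bound on the variables $v_{ij}^{(T)}$. They do not depend on $n$, $t$, $e$ or $\Phi$.

\medskip
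\emph{Step 1. A formula for the derivative.}
Define
\[
\psi_e(s)=\phi(B+sE_e/\sqrt n),\qquad r_e(s)=\psi_e'(s)-\psi_e'(0)-s\psi_e''(0).
\]
Integrate by parts in the Gaussian variables. The diagonal of $H$ has the law of the diagonal of $W$, so the diagonal terms cancel, and
\[
\frac d{dt}\E\phi(H_t)=\frac1{2(1-t)}\sum_e\E\big[(1-t)\psi_e''(0)-x_e\psi_e'(0)\big].
\]
The variables $\alpha_e=\psi_e'(-x_e)$ and $\beta_e=\psi_e'(1-x_e)-\psi_e'(-x_e)$ are independent of $x_e$, and
\[
\psi_e'(0)=\alpha_e+x_e\psi_e''(0)-r_e(-x_e),\qquad\psi_e''(0)=\beta_e-r_e(1-x_e)+r_e(-x_e).
\]
Since $\E x_e=0$ and $\E x_e^2=1-t$, the terms containing $\alpha_e$ and $\beta_e$ have mean zero. Therefore
\begin{equation}\label{stein}
\frac d{dt}\E\phi(H_t)=\frac1{2(1-t)}\sum_e\E\Big[x_er_e(-x_e)+(x_e^2-1+t)\big(r_e(1-x_e)-r_e(-x_e)\big)\Big].
\end{equation}

\medskip
\emph{Step 2. Linearization of $F$.}
For $a\in(\mathbb C^{n\times n})^T$ let
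\[
\varrho(s,a)=\frac1{\sqrt n}\big\langle\nabla\Phi(F(B)+sa/\sqrt n)-\nabla\Phi(F(B)),a\big\rangle-\frac sn\nabla^2\Phi(F(B))[a,a].
\]
We have $\varrho(0,a)=0$, and by \eqref{Phi},
\begin{align}
|\varrho(s,a)-\varrho(s',a)|&\le2Ln^{-2}|s-s'|\,|a|^2,\label{lips}\\
|\varrho(s,a)-\varrho(s,a')|&\le2Ln^{-2}|s|\,|a-a'|\,(|a|+|a'|).\label{lipa}
\end{align}
Put $B_s=B+sE_e/\sqrt n$, $a_e^{(2)}=D^2F(B)[E_e,E_e]$ and $a_e^{(3)}=D^3F(B)[E_e,E_e,E_e]$. For bounded $s$, \eqref{duh} gives
\begin{align*}
F(B_s)&=F(B)+\frac s{\sqrt n}a_e+O(n^{-1}),\\
DF(B_s)[E_e]&=a_e+\frac s{\sqrt n}a_e^{(2)}+\frac{s^2}{2n}a_e^{(3)}+O(n^{-3/2}).
\end{align*}
Insert this in $\psi_e'(s)=n^{-1/2}\langle\nabla\Phi(F(B_s)),DF(B_s)[E_e]\rangle$ and use \eqref{Phi}. The term containing $a_e^{(2)}$ cancels against the corresponding part of $s\psi_e''(0)$, and we find
\begin{equation}\label{lin}
r_e(s)=\varrho(s,a_e)+\frac{s^2}{2n^{3/2}}\langle\nabla\Phi(F(B)),a_e^{(3)}\rangle+O(n^{-5/2}).
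\end{equation}

For any choice of signs, Duhamel's formula writes each component of $\sum_e\pm a_e^{(3)}$ as an integral of matrices
\[
e^{\ii\sigma_0B}\Big(\sum_e\pm E_ee^{\ii\sigma_1B}E_ee^{\ii\sigma_2B}E_e\Big)e^{\ii\sigma_3B}.
\]
The summand indexed by $e$ is supported on $e\times e$, and its entries have modulus at most one. So the sum has off-diagonal entries bounded by $1$ and diagonal entries bounded by $n$. Hence $|\sum_e\pm a_e^{(3)}|=O(n^{3/2})$, and consequently
\[
\sum_e|\langle\nabla\Phi(F(B)),a_e^{(3)}\rangle|=O(n).
\]
We may therefore replace $r_e(s)$ by $\varrho(s,a_e)$ in \eqref{stein}, with a total error $O(n^{-1/2})$. Since $|a_e|^2\le2T^2$, \eqref{lips} now gives the last assertion of the lemma.

\medskip
\emph{Step 3. Large entries.}
Let $\nu_i$ be the spectral measure of $B$ at $\mathbf e_i$. By \eqref{DF}, $|a_e|^2\le4\iint\kappa(x-y)\nu_i(dx)\nu_j(dy)$. Lemma \ref{lem.known}(2) and \eqref{kappa} show that
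\begin{equation}\label{ae}
\max_e|a_e|^2\le11T
\end{equation}
with probability tending to one. The complementary event contributes $o(1)$ to \eqref{stein}. By \eqref{lips} and \eqref{UI}, the terms with $|v^{(T)}_{ij}|>R$ contribute at most $CLT\epsilon(R)+o(1)$.

What remains is a sum of three expressions of the form
\begin{equation}\label{rest}
\sum_e\E\big[c_e\,\varrho(s_e,a_e)\big],\qquad|c_e|\le R^2,\quad|s_e|\le2R,
\end{equation}
where $c_e$ and $s_e$ are functions of $H$.

\medskip
\emph{Step 4. Reduction to a small subspace.}
Split the Gaussian component, with independent GOE matrices $W'$ and $W''$:
\[
B=\sqrt{1-\tau}\,A+\sqrt\tau\,W'',\qquad A=\frac{\sqrt{1-t}\,H+\sqrt{t-\tau}\,W'}{\sqrt{1-\tau}} .
\]
Then $A$ is a regular Wigner matrix. Put $h=N/T\le1$. The points of $h\mathbb Z\cap(-2,2)$ cut $\mathbb R$ into intervals $J$, which we call windows. Each has $\rho(J)\le h/\pi$. Let $P_J=1_J(A)$, and define an orthogonal projection on the space of matrices by
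\[
\Pi E=\sum_JP_JEP_J .
\]
It does not depend on $W''$. Put
\[
E_e^\circ=\Pi E_e,\qquad a_e^\circ=DF(B)[E_e^\circ].
\]
We claim that
\begin{equation}\label{far}
\limsup_n\frac1{n^2}\,\E\sum_e|a_e-a_e^\circ|^2\le\frac{CT}{\sqrt N}.
\end{equation}

The matrices $E_e/\sqrt2$ are orthonormal, so the sum is at most twice the squared Hilbert--Schmidt norm of the operator $DF(B)(1-\Pi)$. By \eqref{DF}, with the eigenpairs of $B$, this squared norm equals
\[
\sum_{a,b}\kappa(\lambda_a-\lambda_b)\sum_{J\ne J'}|P_J\mathbf u_a|^2|P_{J'}\mathbf u_b|^2 .
\]
Apply Lemma \ref{lem.joint} with $q=\sqrt{1-\tau}$. The left side of \eqref{far} is then at most
\[
2\iint\kappa(y-y')\,1_{\{x,\,x'\text{ lie in different windows}\}}\,\pi(dx,dy)\,\pi(dx',dy').
\]
Put $r=\sqrt N/T$. If $x$ and $x'$ lie in different windows, then one of $|x-y|$, $|x'-y'|$, $|y-y'|$ exceeds $r$, or else $y$ is within $2r$ of a cut point. By \eqref{kappa}, $\sup_y\int\kappa(y-y')\rho(dy')\le CT$. So the first two cases contribute at most $CT\tau/r$, by \eqref{joint}. The third contributes at most $C\int_{|u|>r}\kappa\le C/r$, and the fourth at most $CTr/h$. Each of these is at most $CT/\sqrt N$, which proves \eqref{far}.

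By \eqref{lipa}, \eqref{ae}, \eqref{far} and the Cauchy--Schwarz inequality, replacing $a_e$ by $a_e^\circ$ changes \eqref{rest} by at most $CLR^3TN^{-1/4}+o(1)$.

\medskip
\emph{Step 5. Cancellation between different entries.}
For a symmetric matrix $Y$ define the bilinear form
\[
\mathcal Q(Y)[E,E']=\nabla^2\Phi(F(Y))\big[DF(Y)[E],DF(Y)[E']\big].
\]
Its operator norm is at most $LT^2/n$. Put $B_u^\circ=B+uE_e^\circ/\sqrt n$. For bounded $u$ we have $F(B_u^\circ)=F(B)+ua_e^\circ/\sqrt n+O(n^{-1})$ and $DF(B_u^\circ)[E_e^\circ]=a_e^\circ+O(n^{-1/2})$. The fundamental theorem of calculus, applied to $u\mapsto\nabla\Phi(F(B_u^\circ))$, gives
\begin{equation}\label{ftc}
\varrho(s,a_e^\circ)=\frac1n\int_0^s\big(\mathcal Q(B_u^\circ)-\mathcal Q(B)\big)[E_e^\circ,E_e^\circ]\,du+O(n^{-5/2}).
\end{equation}

Condition on $H$ and $W'$, and write $\E''$ for the expectation over $W''$. The matrix $B_u^\circ$ is obtained from $B$ by shifting $W''$ by $uE_e^\circ/\sqrt{n\tau}$. The density of $W''$ is proportional to $e^{-n|W''|^2/4}$. So the shift has the likelihood ratio
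\[
\mathcal L_{e,u}=\exp\Big(\frac{u\sqrt n}{2\sqrt\tau}\langle W'',E_e^\circ\rangle-\frac{u^2}{4\tau}|E_e^\circ|^2\Big),
\]
and
\begin{equation}\label{LL}
\E''\mathcal L_{e,u}=1,\qquad \E''\mathcal L_{e,u}\mathcal L_{e',u'}=\exp\Big(\frac{uu'g_{ee'}}{2\tau}\Big),\qquad g_{ee'}:=\langle E_e^\circ,E_{e'}^\circ\rangle .
\end{equation}
Put $\zeta_e=\int_0^{s_e}(\mathcal L_{e,u}-1)\,du$ and $\mathcal T=\sum_ec_e\zeta_e\,E_e^\circ\otimes E_e^\circ$. Then \eqref{ftc} gives
\begin{equation}\label{pair}
\sum_ec_e\,\E''\varrho(s_e,a_e^\circ)=\frac1n\E''\langle\mathcal Q(B),\mathcal T\rangle+O(n^{-1/2}).
\end{equation}

For $e=\{i,j\}$ and $e'=\{i',j'\}$ we have
\[
g_{ee'}=2\sum_J\big((P_J)_{ii'}(P_J)_{jj'}+(P_J)_{ij'}(P_J)_{ji'}\big).
\]
If $e\ne e'$, each product contains an off-diagonal entry. Also $\sum_J\rho(J)^2\le h/\pi$. So Lemma \ref{lem.known}(2) shows that, with probability tending to one,
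\begin{equation}\label{good}
\max_eg_{ee}\le h,\qquad\max_{e\ne e'}|g_{ee'}|\le h^2/2,\qquad\operatorname{rank}\Pi=\sum_J(\tr P_J)^2\le hn^2 .
\end{equation}
This event depends only on $A$. By \eqref{lips}, its complement contributes $o(1)$. On the event \eqref{good}, Bessel's inequality gives $\sum_{e'}g_{ee'}^2\le2g_{ee}\le2h$, and hence
\[
\sum_{e,e'}|g_{ee'}|^3\le n^2h^3 .
\]

The ratio $h/\tau=N/\theta$ does not depend on $T$. So \eqref{LL} gives $|\E''\zeta_e\zeta_{e'}|\le C_*|g_{ee'}|/h$, and
\[
\E''|\mathcal T|^2=\sum_{e,e'}c_ec_{e'}\,g_{ee'}^2\,\E''\zeta_e\zeta_{e'}\le C_*n^2h^2 .
\]
The operator $\mathcal T$ acts on the range of $\Pi$, so its trace norm is at most $\sqrt{hn^2}\,|\mathcal T|$. The first term on the right of \eqref{pair} is therefore bounded by
\[
\frac1n\cdot\frac{LT^2}n\cdot\sqrt h\,n\cdot C_*nh\le C_*T^2h^{3/2}\le C_*\sqrt T .
\]
Together with Steps 3 and 4, this proves the lemma.
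\end{proof}

\section{Haar distribution of $o(n)$ rows}
We deduce Theorem \ref{th.2} from Theorem \ref{th.1} by averaging over permutations. We first need an estimate for compressions of exchangeable matrices.

\begin{lem}\label{lem.exch}
Let $n\ge4$. Let $Z$ be a random symmetric matrix with $\|Z\|_{op}\le1$ whose law is invariant under conjugation by permutation matrices. For every deterministic $k$-frame $X$,
\[
\E|X^\tp ZX|^2\le C\Big(k\,\E Z_{11}^2+\frac{k^2}n+\frac{|X^\tp\one|^2}n\Big).
\]
\end{lem}

\begin{proof}
Let $Z^{\rm off}$ be the off-diagonal part of $Z$. Define $\mathbf w$ by $(n-2)\mathbf w+(\one^\tp\mathbf w)\one=Z^{\rm off}\one$. Then $|\mathbf w|\le Cn^{-1/2}$, and
\[
Z=Z^0+\mathbf w\one^\tp+\one\mathbf w^\tp+\mathrm{diag}(Z_{ii}-2w_i),
\]
where $Z^0$ has zero diagonal and zero row sums. It is the orthogonal projection of $Z$ onto such matrices, so $|Z^0|^2\le n$.

The two rank-one terms contribute at most $C|X^\tp\one|^2/n$. By exchangeability, the diagonal term contributes at most $Ck\,\E(Z_{11}-2w_1)^2\le Ck(\E Z_{11}^2+1/n)$.

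Let $s=\E(Z^0_{12})^2\le1/(n-1)$. The vanishing of the row sums gives
\[
\E Z^0_{12}Z^0_{13}=-\frac s{n-2},\qquad\E Z^0_{12}Z^0_{34}=\frac{2s}{(n-2)(n-3)} .
\]
So the second moment matrix of $(Z^0_{ij})_{i<j}$ has absolute row sums $4s$, and thus norm at most $4s$. Hence $\E\langle\mathbf x,Z^0\mathbf x'\rangle^2\le8s$ for all unit vectors $\mathbf x,\mathbf x'$. Summing over the $k^2$ pairs of columns of $X$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.2}]
Write $X=X_n$ and $U=U_n$, and let $\Xi$ be the vector of rounded eigenvalues. Since $\E\tr M_n^2=O(n)$, its entropy is $O(n^{3/2})$. The law of $(\Xi,U)$ is unchanged when $U$ is multiplied on the left by a permutation matrix.

If $\mu$ is symmetric, the same holds for diagonal sign matrices $D$, so we may replace $X$ by $DX$. The average of $|X^\tp D\one|^2$ over all $D$ is $k$. Thus in all cases we may assume that $|X^\tp\one|^2=o(nk)$.

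Fix $\varepsilon>0$, and let $V=U_BO$ be the matrix in \eqref{model}. By \eqref{model} and Corollary \ref{cor.1}(3), we can realize $V$ independently of $\Xi$ with $\limsup\E\|U-V\|^2\le\varepsilon^2$. Let $S$ be an independent uniform permutation matrix. The pair $(\Xi,SU)$ has the law of $(\Xi,U)$. The matrix $SV$ has the law of $V$ and is independent of $\Xi$. The matrix $\E S^\tp XX^\tp S$ has the eigenvalue $|X^\tp\one|^2/n$ on $\one$, and an eigenvalue at most $k/(n-1)$ on $\one^\perp$. Therefore
\begin{equation}\label{avg}
\E|(SU)^\tp X-(SV)^\tp X|^2\le\frac k{n-1}\E|U-V|^2+\frac{4|X^\tp\one|^2}n\le(\varepsilon^2+o(1))k .
\end{equation}

It remains to compare the law of $V^\tp X$ with that of a Haar frame. Let $m_j=\#I_j$, so that $m_j\ge k$ for large $n$. Let $P_j$ be the projection onto the columns of $U_B$ indexed by $I_j$. By the polar decomposition, the rows of $V^\tp X=O^\tp U_B^\tp X$ indexed by $I_j$ can be written as
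\[
Q^{(j)}(X^\tp P_jX)^{1/2},
\]
where the $Q^{(j)}$ are independent Haar $k$-frames in $\mathbb R^{m_j}$, independent of $B$. Let $Q^*$ be the matrix with blocks $\sqrt{m_j/n}\,Q^{(j)}$, and put $Z_j=P_j-(m_j/n)I$. Then
\[
\E|V^\tp X-Q^*|^2\le\sum_{j=1}^p\frac n{m_j}\E|X^\tp Z_jX|^2 .
\]
With probability tending to one, $P_j$ lies between the spectral projections of $B$ for two fixed intervals whose $\rho$-masses are arbitrarily close to $1/p$. So Lemma \ref{lem.known}(2) gives $\E(Z_j)_{11}^2\to0$. Since $p$ is fixed and $k=o(n)$, Lemma \ref{lem.exch} shows that the last sum is $o(k)$.

The same computation applies when $B$ is the GOE. In that case $V^\tp X$ is a Haar frame, while the law of $Q^*$ is unchanged. Hence, for our $B$, the frame $(SV)^\tp X$ can be coupled with a Haar frame $Q_n$ with mean square error $o(k)$. We generate $Q_n$ from $(SV)^\tp X$ and independent randomness, so it is independent of $\Xi$. Combining this with \eqref{avg} and letting $\varepsilon\to0$ slowly proves \eqref{rows}.

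For the converse, suppose that \eqref{rows} holds with $k\ge cn$ coordinate vectors. Then
\[
\E|X^\tp U\Gamma U^\tp X-Q_n^\tp\Gamma Q_n|^2\le16\,\E|U^\tp X-Q_n|^2=o(n).
\]
The frame $Q_n$ has the law of $U_W^\tp X$, where $U_W$ is the eigenvector matrix of a GOE matrix $W$. By \eqref{sc}, the principal submatrices $X^\tp M_nX$ and $X^\tp WX$ can then be coupled with mean square error $o(n)$. Their off-diagonal entries force this error to be at least
\[
\frac{k(k-1)}n\,\mathcal W_2(\mu,N(0,1))^2 .
\]
Hence $\mu=N(0,1)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal. Bulk universality for generalized Wigner matrices with few moments. Probab. Theory Relat. Fields 173 (2019).
\bibitem{AGZ} G. W. Anderson, A. Guionnet, O. Zeitouni. An Introduction to Random Matrices. Cambridge University Press (2010).
\bibitem{BS} \'A. Backhausz, B. Szegedy. On the almost eigenvectors of random regular graphs. Ann. Probab. 47 (2019).
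\bibitem{BP} Z. D. Bai, G. M. Pan. Limiting behavior of eigenvectors of large Wigner matrices. J. Stat. Phys. 146 (2012).
\bibitem{BBS} Z. G. Bao, T. Bucht, K. Schnelli. Order statistics for edge eigenvectors of Wigner matrices. arXiv:2606.17425.
\bibitem{BPZ} Z. G. Bao, G. M. Pan, W. Zhou. Universality for a global property of the eigenvectors of Wigner matrices. arXiv:1211.2507.
\bibitem{BG} F. Benaych-Georges. Eigenvectors of Wigner matrices: universality of global fluctuations. arXiv:1104.1219.
\bibitem{BL} L. Benigni, P. Lopatto. Quantitative eigenvector universality for generalized Wigner matrices. arXiv:2606.06419.
\bibitem{Bon} T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. Probab. Theory Relat. Fields 178 (2020).
\bibitem{BLZ} C. Bordenave, G. Lugosi, N. Zhivotovskiy. Noise sensitivity of the top eigenvector of a Wigner matrix. Probab. Theory Relat. Fields 177 (2020).
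\bibitem{BY} P. Bourgade, H.-T. Yau. The eigenvector moment flow and local quantum unique ergodicity. Commun. Math. Phys. 350 (2017).
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder. Eigenstate thermalization hypothesis for Wigner matrices. Commun. Math. Phys. 388 (2021).
\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau, J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. Adv. Math. 229 (2012).
\bibitem{KY} A. Knowles, J. Yin. Eigenvector distribution of Wigner matrices. Probab. Theory Relat. Fields 155 (2013).
\bibitem{LL} J.-M. Lasry, P.-L. Lions. A remark on regularization in Hilbert spaces. Israel J. Math. 55 (1986).
\bibitem{MY} J. Marcinek, H.-T. Yau. High dimensional normality of noisy eigenvectors. Commun. Math. Phys. 395 (2022).
\bibitem{Mar} K. Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. Ann. Probab. 24 (1996).
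\bibitem{NS} A. Nica, R. Speicher. Lectures on the Combinatorics of Free Probability. Cambridge University Press (2006).
\bibitem{Osm} M. Osman. Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices. arXiv:2609.11630.
\bibitem{OV} F. Otto, C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. J. Funct. Anal. 173 (2000).
\bibitem{Sil} J. W. Silverstein. Weak convergence of random functions defined by the eigenvectors of sample covariance matrices. Ann. Probab. 18 (1990).
\bibitem{TV} T. Tao, V. Vu. Random matrices: universal properties of eigenvectors. Random Matrices Theory Appl. 1 (2012).
\bibitem{ZK} X. Zhu, D. Kunisky. Generalized noise sensitivity of eigenvectors: all eigenvectors, inhomogeneous variance profiles, and dependent resampling. arXiv:2602.15994.
\end{thebibliography}

\end{document}
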